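\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tor}{\mathrm{t}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Aspherical manifolds of finite $K$-area, and the limits of pairing with almost flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
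A standard way to show that a $K$-homology class of a manifold is seen by the fundamental group is to pair it with a vector bundle of very small curvature. It has long been asked whether closed aspherical manifolds always carry enough such bundles, and in particular whether they always have infinite $K$-area in the sense of Gromov.

In this paper we show that they do not. In every dimension at least sixteen we construct a closed aspherical manifold over which every sufficiently flat bundle, of whatever rank, is trivial. More generally, the almost flat $K$-theory of any finite complex is that of a closed aspherical manifold. The fundamental groups are exact. As a result, the primary and secondary pairings detect every $K$-homology class of these manifolds when infinite-dimensional representations are allowed, although they can vanish identically on approximate finite-dimensional ones.
\end{abstract}

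\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold with fundamental group $\Gamma$. Vector bundles give two numerical tests for its $K$-homology classes. One is the primary, or index, pairing $K_0(M)\times K^0(M)\to\Z$. The other is the secondary pairing
$$
\langle\cdot,\cdot\rangle_{\mathrm{II}}:\tor K_1(M)\times \tor K^0(M)\to \Q/\Z
$$
between torsion subgroups, studied by Willett in \cite{WilSec}. For applications one wants the test bundles to come from $\Gamma$. Flat bundles do so, and on them the secondary pairing is a relative eta invariant \cite[Theorem 4.5]{WilSec}. However, flat bundles are too scarce. Their rational Chern classes vanish, and even on an aspherical manifold they need not generate the torsion in $K^0(M)$ \cite{WilAS}.

The usual remedy is to allow \emph{almost flat} bundles, which correspond to approximate representations of $\Gamma$. Gromov and Lawson \cite{GL} used these to obstruct positive scalar curvature, and Connes, Gromov and Moscovici \cite{CGM} used them to prove cases of the Novikov conjecture. Gromov \cite{Gro96} measured their supply by the \emph{$K$-area}. For a closed oriented Riemannian manifold of even dimension, this is the supremum of $\|R^E\|^{-1}$ over all Hermitian bundles $E$ with unitary connection that have a non-zero Chern number.\footnote{Here $\|R^E\|$ is the supremum of the operator norms of the curvature on unit bivectors. The rank of $E$ is finite but unrestricted. Finiteness of the $K$-area does not depend on the metric.}

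The question of whether classifying spaces always have enough almost flat bundles goes back to \cite{CGM,Gro95,Gro96}. Its best-known form asks whether every closed aspherical manifold has infinite $K$-area. Our first theorem answers this negatively, in a strong form.

\begin{theorem}\label{intro area}
For every $n\geq 16$ there is a closed, orientable, aspherical smooth $n$-manifold $M$ with the following property. For each Riemannian metric on $M$ there is $\epsilon>0$ such that every Hermitian vector bundle over $M$ admitting a unitary connection with $\|R^E\|<\epsilon$ is trivial.

In particular, $M$ has finite $K$-area if $n$ is even. Moreover, $M\times N$ has finite $K$-area for every closed connected oriented manifold $N$ with $n+\dim N$ even.
\end{theorem}

This comes from a realization theorem, which says that asphericity forces no almost flat bundles to exist. See Definition \ref{af def} for $\epsilon$-flat bundles and the subgroup $K^0_{\af}$ of almost flat classes.

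\begin{theorem}\label{intro real}
Let $X$ be a finite connected simplicial complex, and let $n\geq\max\{16,2\dim X+2\}$. Then there are a closed, orientable, aspherical smooth $n$-manifold $M$ and a map $f:M\to X$ with the following properties.
\begin{enumerate}[(i)]
\item The map $f$ is split surjective on homology and $K$-homology, and split injective on $K$-theory.
\item For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-flat bundle over $M$ is isomorphic to the pullback of an $\epsilon$-flat bundle over $X$. Moreover, $f^*:K^0_{\af}(X)\to K^0_{\af}(M)$ is an isomorphism.
\item The group $\pi_1(M)$ is exact.
\end{enumerate}
If $X$ is simply connected, every sufficiently flat bundle over $M$ is trivial.
\end{theorem}

As far as we know, all previous results on aspherical manifolds point the other way. Gromov \cite{Gro96} showed that non-positively curved manifolds with residually finite fundamental group have infinite $K$-area. Dadarlat \cite{Dad}, building on work of Kubota, showed that all of $K^0(B\Gamma)$ is almost flat if $B\Gamma$ is finite and $\Gamma$ is exact and, for example, residually finite. Willett \cite{WilAS} identifies $K^0(B\Gamma)$ with a ring of approximate representations for many groups with the Haagerup property, and describes related results of Dadarlat-Glebe and Weinberger-Wu-Yu. Each of these results has a finite-dimensional approximation hypothesis. Theorem \ref{intro real} shows that this hypothesis cannot be removed from Dadarlat's theorem, even rationally and for closed manifolds.

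The proof has an analytic part and a geometric part. The analytic part is a group with a finite classifying space and an element that no approximate representation can see. The mechanism here is not ours. The use of a Kazhdan subgroup conjugate to a proper subgroup of itself comes from the 2026 constructions of non-sofic groups by OpenAI and of non-MF groups by Eckhardt \cite{Eck}. Rescaled Hilbert-Schmidt norms and cocycles are used for this purpose by Fournier-Facio, Sauer and Schesler \cite[Appendix A]{FSS}. We give a complete proof of the version we need.

The geometric part is the main new ingredient. Davis's reflection trick \cite{Dav83} places any finite aspherical complex inside a closed aspherical manifold. On its own this is of no help: it creates a residually finite quotient, virtually a Coxeter group, that carries the fundamental class and hence supplies almost flat bundles. We therefore leave one family of mirrors unreflected. The resulting boundary components normally generate the unwanted part of the group. They are also all copies of one manifold, Tomei's \cite{Tom}, which depends only on the dimension. So we can build that manifold into the chamber in advance and make its fundamental group invisible there. Gluings in the style of graph manifolds then pass the invisibility to every boundary component. Tomei's manifold plays a universal role of a different kind in work of Gaifullin \cite{Gai}.

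\subsection{Applications and examples}

The groups above are well behaved for the Novikov conjecture: what fails is finite-dimensionality. To make this precise, let $\mu:K_*(M)\to K_*(C^*\Gamma)$ be the assembly map. As in \cite{WilSec}, write $k^i(C^*\Gamma)$ for the kernel of the primary pairing on $K^i(C^*\Gamma)$.

\begin{theorem}\label{intro pair}
Let $X$ be simply connected, let $M$ be as in Theorem \ref{intro real}, and let $\Gamma=\pi_1(M)$.
\begin{enumerate}[(i)]
\item If $V$ and $W$ are sufficiently flat bundles over $M$ of the same rank, then all primary and secondary pairings with $[V]-[W]$ vanish. If $V$ and $W$ are flat, their relative eta invariant vanishes in $\R/\Z$ on every geometric cycle representing a torsion class in $K_1(M)$.
\item If $x\in K_i(M)$ has infinite order, then $\langle y,\mu(x)\rangle\neq0$ for some $y\in K^i(C^*\Gamma)$. If $x$ is a non-zero torsion class, then $\langle y,\mu(x)\rangle_{\mathrm{II}}\neq 0$ for some $y\in k^{i+1}(C^*\Gamma)$.
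\end{enumerate}
\end{theorem}

For these groups, the Atiyah-Segal homomorphism of \cite{WilAS} from approximate representations to $K^0(B\Gamma)$ has image $\Z$, although $K^0(B\Gamma)$ contains $K^0(X)$ as a direct summand. The theorem also shows that infinite-rank bundles, as used by Hanke and Schick \cite{HS}, cannot in general be replaced by finite-rank ones. We do not know what happens in dimensions four to fifteen, and we make no claim about the $K$-area of universal covers.

\subsection{Outline of the paper}

Section \ref{prelim sec} fixes conventions. Section \ref{group sec} constructs the group, and Section \ref{man sec}, the main part of the paper, constructs the manifolds. Section \ref{bundle sec} passes from groups to bundles and proves Theorems \ref{intro area} and \ref{intro real}. Section \ref{pair sec} proves Theorem \ref{intro pair} and gives examples.

\section{Preliminaries and notation}\label{prelim sec}

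This section collects definitions and standard facts. Groups are countable and discrete, $C^*\Gamma$ is the maximal group $C^*$-algebra, and $\nc{S}$ is the normal closure of a subset $S$.

A \emph{matrix corona} is a $C^*$-algebra
$$
\cQ=\prod_k M_{d_k}(\C)\Big/\bigoplus_k M_{d_k}(\C).
$$
In any quotient $\prod B_k/\bigoplus B_k$ of unital $C^*$-algebras, projections and unitaries lift. Moreover, projection lifts of equivalent projections are equivalent for all large $k$. Taking bounded logarithms shows that the unitary group $U(\cQ)$ is path connected. Comparing ranks shows that $\cQ$ is finite: if $p\leq q$ are equivalent projections in $\cQ$, then $p=q$.

\begin{definition}
An \emph{asymptotic representation} of $\Gamma$ is a homomorphism $\Gamma\to U(\cQ)$ for some matrix corona $\cQ$. An element of $\Gamma$ is \emph{invisible} if it lies in the kernel of every asymptotic representation.
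\end{definition}

The invisible elements form a normal subgroup, and group homomorphisms take invisible elements to invisible elements.

We use two facts about a group $H$ with property (T). There is a \emph{Kazhdan projection} $p_H\in C^*H$, which acts in every unitary representation as the projection onto the fixed vectors \cite{Val}. Also, every $1$-cocycle of $H$ in a unitary representation is a coboundary \cite[Theorem 2.12.4]{BHV}.

We also use graphs of spaces \cite{SW}. If the vertex and edge spaces are aspherical and the attaching maps are $\pi_1$-injective, then the total space is aspherical and the vertex groups inject into its fundamental group.

The class of exact groups contains linear groups \cite{GHW} and fundamental groups of finite locally CAT(0) cube complexes \cite{CN}. It is closed under subgroups, extensions, increasing unions, and fundamental groups of graphs of groups \cite[Chapter 5]{BO}.

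\begin{definition}\label{af def}
Let $Y$ be a finite connected simplicial complex, covered by the open stars $U_i$ of its vertices. A Hermitian bundle over $Y$ is \emph{$\epsilon$-flat} if it has unitary trivializations over the $U_i$ whose transition functions satisfy
$$
\|g_{ij}(x)-g_{ij}(y)\|<\epsilon\quad\text{for all } x,y\in U_i\cap U_j.
$$
We write $K^0_{\af}(Y)$ for the group of classes that, for every $\epsilon>0$, are differences of $\epsilon$-flat bundles.
\end{definition}

The group $K^0_{\af}(Y)$ is independent of the triangulation and is preserved by pullback. If $Y$ is a smoothly triangulated closed Riemannian manifold, parallel transport from the vertices shows that a bundle with $\|R^E\|<\epsilon$ is $C\epsilon$-flat, where $C$ does not depend on the bundle. See \cite{CD,Hun} for these facts.

\section{A group with an invisible element}\label{group sec}

In this section we prove the following result, which contains all the analysis we need.

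\begin{proposition}\label{group}
There are an exact group $D$ with a finite seven-dimensional classifying space, and an element $w\in D$ of infinite order, such that $w$ is invisible and $D/\nc{w}$ is a finitely generated free group.
\end{proposition}

Let $\Lambda$ be the kernel of $SL_3(\Z)\to SL_3(\Z/3)$, and let $H=\Z^3\rtimes\Lambda$. Then $H$ is torsion-free and linear, and has property (T) \cite[Section 1.7]{BHV}. The group $\Lambda$ has a finite three-dimensional classifying space \cite{Sou}, so $H$ has a finite six-dimensional one.

Define an injective endomorphism of $H$ by $\theta(v,\lambda)=(2v,\lambda)$, and put $H_0=\theta(H)$. Fix $a\in H\setminus H_0$ and non-trivial generators $h_1,\dots,h_l$ of $H$. Let $D$ be obtained from $H$ by adjoining generators $t,z,s_1,\dots,s_l$ and relations
\begin{equation}\label{pres}
tht^{-1}=\theta(h),\qquad z\theta(h)z^{-1}=\theta(h),\qquad s_ih_is_i^{-1}=w
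\end{equation}
for $h\in H$ and $1\leq i\leq l$, where $w:=aza^{-1}z^{-1}$.

\begin{proof}[Proof of Proposition \ref{group}]
Adjoining $t$ and $z$ gives two HNN extensions over copies of $H$. As $a\notin H_0$, Britton's lemma shows that $w$ has infinite order in the resulting group. Adjoining the $s_i$ therefore gives HNN extensions over $\Z$. Hence $D$ is exact and has a finite seven-dimensional classifying space. Line \eqref{pres} shows that $\nc{w}=\nc{H}$, and the quotient by this subgroup is free on $t,z,s_1,\dots,s_l$.

It remains to show that an asymptotic representation $\pi:D\to U(\cQ)$ is trivial on $H$. Extend $\pi$ to $C^*D$, and put $q=1-\pi(p_H)$. We must show that $q=0$, so suppose not. Lift $q$ to projections $q_k$ of rank $r_k$. Passing to a subsequence, we may assume that $r_k\geq1$ for all $k$.

Let $\cH$ be the ultraproduct, along a free ultrafilter, of the Hilbert spaces $M_{d_k}(\C)$ with norms
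$$
\|x\|_k^2=\mathrm{Tr}(x^*x)/r_k.
$$
The algebra $\cQ$ acts on $\cH$ by left and by right multiplication. Let $J\subseteq\cQ$ consist of the elements having a bounded lift $(x_k)$ with $\mathrm{rank}(x_k)=O(r_k)$. This is a two-sided ideal, not necessarily closed. Such a lift defines a vector $\widehat{x}\in\cH$. The vector does not depend on the lift, since the difference of two such lifts has rank $O(r_k)$ and operator norm tending to zero. The map $x\mapsto\widehat{x}$ is a $\cQ$-bimodule map, so its kernel $J_0$ is also a two-sided ideal in $\cQ$. Note that $q\in J$ and $\|\widehat{q}\|=1$.

Conjugation by unitary lifts of the $\pi(g)$ defines an asymptotic representation $\rho$ of $D$ in the matrix corona
$$
\cQ'=\prod_k\mathcal{B}(M_{d_k}(\C))\Big/\bigoplus_k\mathcal{B}(M_{d_k}(\C)),
$$
where $M_{d_k}(\C)$ is regarded as a Hilbert space. This algebra acts on $\cH$. In $C^*D$ we have $p_H\leq p_{H_0}=tp_Ht^{-1}$. As $\cQ'$ is finite, $\rho(p_H)=\rho(p_{H_0})$. Hence
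\begin{equation}\label{fixed}
\text{every vector in $\cH$ fixed by $\rho(H_0)$ is fixed by $\rho(H)$.}
\end{equation}

For $h\in H$ we have $\pi(h)-1=(\pi(h)-1)q\in J$, and therefore
$$
b(h):=\pi(hzh^{-1})-\pi(z)\in J.
$$
As $b(gh)=\pi(g)b(h)\pi(g)^{-1}+b(g)$, the map $h\mapsto\widehat{b(h)}$ is a cocycle for $\rho|_H$. By property (T), it has the form $h\mapsto\rho(h)\xi-\xi$ for some $\xi\in\cH$. It vanishes on $H_0$, because $z$ commutes with $H_0$. By line \eqref{fixed}, it vanishes on all of $H$. In particular,
$$
\pi(w)-1=b(a)\pi(z)^{-1}\in J_0.
$$

The set of $g\in D$ with $\pi(g)-1\in J_0$ is a normal subgroup. It contains $w$, so it contains $H$. It follows that $\widehat{q}$ is fixed under left multiplication by $\pi(H)$, and so under left multiplication by $\pi(p_H)=1-q$. This gives $\widehat{q}=0$, a contradiction.
\end{proof}

\section{Construction of the manifolds}\label{man sec}

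In this section we prove the following theorem, from which our results on bundles will follow.

\begin{theorem}\label{man}
Let $X$ and $n$ be as in Theorem \ref{intro real}. There are a closed, orientable, aspherical smooth $n$-manifold $M$ and a map $f:M\to X$ satisfying parts (i) and (iii) of that theorem, and also the following. There are a finitely generated free group $F$ and a surjection
$$
\phi:\pi_1(M)\to\pi_1(X)*F
$$
whose kernel consists of invisible elements. Moreover, $f_*=r\circ\phi$ for a homomorphism $r:\pi_1(X)*F\to\pi_1(X)$ that is the identity on $\pi_1(X)$.
\end{theorem}

Subsection \ref{tomei sec} recalls the reflection construction and defines Tomei's manifold. Subsection \ref{chamber sec} builds a chamber with that manifold in its boundary. Subsection \ref{reflect sec} reflects the chamber in all but one family of mirrors, and Subsection \ref{close sec} closes up the result. Throughout, we put $m=n-1$ and let $C=(\Z/2)^{m-1}$, with basis $e_0,\dots,e_{m-2}$.

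\subsection{Reflections and Tomei's manifold}\label{tomei sec}

Let $B$ be a CW complex with a locally finite family of subcomplexes $(B_s)_{s\in S}$, called mirrors. Let $W$ be the right-angled Coxeter group on $S$ in which $s$ and $s'$ commute when $B_s\cap B_{s'}\neq\varnothing$. Define
$$
\cU(W,B)=(W\times B)/\sim,
$$
where the equivalence relation is generated by $(v,x)\sim(vs,x)$ for $x\in B_s$. We need the following result; see \cite[Chapters 8, 9 and 11]{Dav08}.

\begin{theorem}[Davis]\label{davis}
Suppose that $B$ is contractible, and that every non-empty finite family of pairwise intersecting mirrors has non-empty contractible intersection. Then $\cU(W,B)$ is contractible. \qed
\end{theorem}

If $\sigma$ is a simplex of a triangulated manifold $Y$, write $Y_\sigma$ for the closed star of its barycentre in the second barycentric subdivision. These sets cover $Y$. An intersection $Y_{\sigma_1}\cap\dots\cap Y_{\sigma_k}$ is a cell if the $\sigma_i$ form a chain under inclusion, and is empty otherwise. In particular, these sets satisfy the condition on mirrors in Theorem \ref{davis}, and distinct simplices of the same dimension give disjoint sets.

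Let $\Delta$ be an $(m-1)$-simplex, and let $\Pi=\Delta_\Delta$ be the cell around its barycentre. Combinatorially $\Pi$ is a permutohedron, with a facet $\Pi\cap\Delta_\sigma$ for each proper face $\sigma$ of $\Delta$. Define
$$
Z=(C\times\Pi)/\sim,\qquad (c,x)\sim(c+e_{\dim\sigma},x)\ \text{ for }x\in\Pi\cap\Delta_\sigma.
$$
This is Tomei's manifold. It is closed, connected and of dimension $m-1$, and is oriented by giving adjacent copies of $\Pi$ opposite orientations. Its universal cover is $\cU(W_\Delta,\Pi)$, where $W_\Delta$ is the Coxeter group on the facets of $\Pi$. So $Z$ is aspherical and its fundamental group is linear.

A closed topological manifold of dimension at least five has only finitely many smooth structures up to diffeomorphism \cite{KS}. Let $Z_1,\dots,Z_p$ be a list of those on $Z$.\footnote{Working with the whole list saves us from tracking how corners are smoothed.} The important point is that this list depends only on $m$.

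\subsection{The chamber}\label{chamber sec}

By Leary's version of the Kan-Thurston theorem \cite{Lea}, there are a finite connected locally CAT(0) cube complex $A$ with $\dim A\leq\max\{\dim X,3\}$, and a map $\kappa:A\to X$ that is surjective on $\pi_1$ and an isomorphism on homology. Let $T$ be the $(m-1)$-torus.

\begin{lemma}\label{chamber}
There is a compact, orientable, aspherical smooth $m$-manifold $Q$ containing $A$, with
$$
\partial Q=Z_1\sqcup\dots\sqcup Z_p\sqcup T\sqcup Y,
$$
and with the following properties.
\begin{enumerate}[(i)]
\item The group $G=\pi_1(Q)$ is exact. The groups $\pi_1(Z_i)$ and $\pi_1(T)$ inject into $G$. The manifold $Y$ is connected, and $\pi_1(Y)\to G$ is onto.
\item There is a surjection $\psi:G\to\pi_1(X)*F_0$, with $F_0$ finitely generated and free, whose kernel consists of invisible elements and contains $\pi_1(Z_i)$ and $\pi_1(T)$.
\item There is a map $f_Q:Q\to X$ that is homotopic to $\kappa$ on $A$ and null-homotopic on each $Z_i$ and on $T$. On fundamental groups it is $\psi$ followed by a retraction onto $\pi_1(X)$.
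\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a finite seven-dimensional simplicial classifying space for the group $D$ of Proposition \ref{group}. Our assumption on $n$ implies that $A$ and $K$ embed in $\R^m$ with codimension at least three. Let $N_A$ and $N_K$ be smooth regular neighbourhoods. By general position, each has connected boundary whose fundamental group surjects onto that of the neighbourhood.

Let $Q_0$ be the boundary connected sum of $N_A$, the manifolds $Z_i\times[0,1]$, and $T\times[0,1]$, formed using the ends at $1$. Then $Q_0$ is orientable, and
$$
Q_0\simeq A\vee Z_1\vee\dots\vee Z_p\vee T
$$
is aspherical. Its boundary consists of the $Z_i$, the torus $T$, and a connected manifold $Y_0$ whose fundamental group surjects onto $\pi_1(Q_0)$.

Map $Q_0$ to $X$ using $\kappa$ on $A$ and a constant map on the other wedge summands. The induced map on $\pi_1$ is onto. As $\pi_1(X)$ is finitely presented, its kernel is normally generated by finitely many non-trivial elements $c_j$. These have infinite order, because $\pi_1(Q_0)$ is torsion-free.

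Represent the $c_j$ by disjoint embedded circles in $Y_0$, and represent $w$ by an embedded circle in $\partial N_K$. By orientability, all these circles have tubular neighbourhoods $S^1\times D^{m-2}$ in the boundary. For each $j$, attach a copy of $N_K$ to $Q_0$ by identifying the neighbourhood of $w$ with that of $c_j$, compatibly with orientations. Let $Q$ be the result, with corners rounded, and let $Y$ be the part of its boundary other than the $Z_i$ and $T$.

The space $Q$ is a tree of aspherical spaces whose edge groups are infinite cyclic and inject. So it is aspherical, $G$ is exact, and $\pi_1(Q_0)$ injects into $G$. Deleting tubes around circles does not change the connectedness or fundamental groups of $Y_0$ and $\partial N_K$. Hence $Y$ is connected, and $\pi_1(Y)$ surjects onto $G$. This proves (i).

Each $c_j$ is the image of $w$ under a homomorphism $D\to G$, so it is invisible. The quotient of $G$ by the normal closure of the $c_j$ is the free product of $\pi_1(X)$ and copies of the free group $D/\nc{w}$. This gives (ii).

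Finally, our map $Q_0\to X$ is null-homotopic on the attaching regions. After a homotopy it is constant there, and it then extends by a constant over the copies of $N_K$. This gives (iii).
\end{proof}

\subsection{Partial reflection of the chamber}\label{reflect sec}

Choose a smooth triangulation of the $(m-1)$-manifold $Y$. We use the cells $Y_\sigma$ with $\dim\sigma\leq m-2$ as mirrors, and leave the cells of top-dimensional simplices alone. Define
\begin{equation}\label{P def}
P=(C\times Q)/\sim,\qquad(c,x)\sim(c+e_{\dim\sigma},x)\ \text{ for }x\in Y_\sigma,\ \dim\sigma\leq m-2.
\end{equation}
This is a compact connected $m$-manifold with boundary, oriented by giving adjacent copies of $Q$ opposite orientations. It can be smoothed without changing the smooth structure on $Q$ away from a collar of $Y$ \cite[Section 17]{Dav83}.\footnote{Reflecting in all the cells $Y_\sigma$ is the usual smooth reflection trick. The manifold $P$ is one side of the fixed hypersurface of the additional reflection.} Let $\varrho:P\to Q$ be the folding map $[c,x]\mapsto x$.

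The boundary of $P$ has components of two kinds.
\begin{itemize}
\item There are $2^{m-1}$ copies of each $Z_i$ and of $T$. We call these the \emph{old} components. Each lies in a single copy of $Q$.
\item For each $(m-1)$-simplex $\tau$ of $Y$ there is a \emph{new} component $\varrho^{-1}(Y_\tau)$. The cell $Y_\tau$, with its facets labelled by dimension, is a copy of $\Pi$. So this component is homeomorphic to $Z$, and is therefore diffeomorphic to one of the $Z_i$.
\end{itemize}

The next lemma is the reason for leaving this family of cells unreflected.

\begin{lemma}\label{reflect}
The manifold $P$ is aspherical, its boundary components are $\pi_1$-injective, and $\pi_1(P)$ is exact. The map $\varrho_*:\pi_1(P)\to G$ is onto, and its kernel is normally generated by the fundamental groups of the new boundary components.
\end{lemma}

\begin{proof}
Let $\widetilde{Q}$ be the universal cover of $Q$, and let $\widetilde{Y}$ be the preimage of $Y$, with the lifted triangulation. It is connected by Lemma \ref{chamber}(i). Let $W$ be the right-angled Coxeter group for the mirrors $\widetilde{Y}_\sigma$ with $\dim\sigma\leq m-2$, and write $s_\sigma$ for its generators. The group $G$ permutes these generators and preserves the homomorphism
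$$
\chi:W\to C,\qquad s_\sigma\mapsto e_{\dim\sigma}.
$$

The group $W\rtimes G$ acts properly on $\widetilde{P}:=\cU(W,\widetilde{Q})$, which is contractible by Theorem \ref{davis}. Each point stabilizer is conjugate to a subgroup generated by the $s_\sigma$ in a chain, and $\chi$ is injective on such subgroups. So $\ker\chi\rtimes G$ acts freely. By line \eqref{P def}, the quotient is $P$. Hence $P$ is aspherical,
$$
\pi_1(P)=\ker\chi\rtimes G,
$$
and $\varrho_*$ is the projection onto $G$. The group $W$ is an increasing union of linear groups, so $\pi_1(P)$ is exact.

The old boundary components are $\pi_1$-injective, because their composites with $\varrho$ are. For a top-dimensional simplex $\tau$ of $\widetilde{Y}$, let $W_\tau$ be the subgroup generated by the $s_\sigma$ with $\sigma\subsetneq\tau$. The boundary component of $\widetilde{P}$ containing $\widetilde{Y}_\tau$ is $\cU(W_\tau,\widetilde{Y}_\tau)$, which is contractible by Theorem \ref{davis}. The corresponding new component of $\partial P$ is therefore $\pi_1$-injective, with fundamental group $W_\tau\cap\ker\chi$.

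Let $R\subseteq\ker\chi$ be the normal closure in $\pi_1(P)$ of all the groups $W_\tau\cap\ker\chi$. Since $\chi(W_\tau)=C$, we have $W\rtimes G=\pi_1(P)\,W_\tau$. Moreover $W_\tau$ normalizes $W_\tau\cap\ker\chi$. Thus every conjugate of $W_\tau\cap\ker\chi$ in $W\rtimes G$ is a conjugate by an element of $\pi_1(P)$, and $R$ is normal in $W\rtimes G$.

In $W/R$ we have $s_\sigma=s_{\sigma'}$ whenever $\sigma$ and $\sigma'$ are proper faces of the same dimension in one top-dimensional simplex. As $\widetilde{Y}$ is a connected manifold, any two top-dimensional simplices are joined by a sequence in which consecutive terms share a face of dimension $m-2$. Such a face has faces of every dimension from $0$ to $m-2$. So the image of $s_\sigma$ in $W/R$ depends only on $\dim\sigma$.

These $m-1$ images commute, as one sees by taking a chain of faces. Hence $W/R$ has order at most $|C|$, and $R=\ker\chi$.
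\end{proof}

\subsection{Closing up the boundary}\label{close sec}

There may be far more new components than old ones, so we cannot simply glue each new component to an old one. We get around this by multiplying by a circle and gluing in products with planar surfaces.

Start with the $n$-manifold $P\times S^1$, and carry out two operations.
\begin{enumerate}[(a)]
\item Arrange the $2^{m-1}$ old components $T\times S^1=(S^1)^m$ in pairs. Glue each pair by the map exchanging the first and last coordinates. If necessary, also reflect the second coordinate so that orientations are compatible.
\item Identify each remaining boundary component of $P$, old or new, with one of the $Z_i$, using the given identification for the old ones. Let $b_i\geq2^{m-1}$ be the number of components identified with $Z_i$, and let $S_i$ be a sphere with $b_i$ open discs removed. Attach $Z_i\times S_i$ to these $b_i$ copies of $Z_i\times S^1$ by product maps. Reflect the circle coordinate where necessary so that orientations are compatible.
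\end{enumerate}
The result is a closed, connected, orientable smooth $n$-manifold $M$.

\begin{proof}[Proof of Theorem \ref{man}]
The manifold $M$ is a graph of spaces with vertex spaces $P\times S^1$ and the $Z_i\times S_i$. By Lemma \ref{reflect}, and because $b_i\geq2$, all the vertex and edge spaces are aspherical and all attaching maps are $\pi_1$-injective. So $M$ is aspherical. The vertex groups are exact, so $\pi_1(M)$ is exact.

We now find invisible elements of $\pi_1(M)$. As they form a normal subgroup, base points can be ignored. Each of the following steps uses the previous ones.
\begin{enumerate}[(1)]
\item The fundamental group of every old component of $\partial P$ has invisible image. This follows by applying Lemma \ref{chamber}(ii) to the copy of $Q$ containing that component.
\item The circle factor of $P\times S^1$ is invisible, because operation (a) identifies it with a loop in an old copy of $T$.
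\item The group $\pi_1(Z_i\times S_i)$ is invisible. For the factor $\pi_1(Z_i)$, this holds because one of the boundary components is attached to an old copy of $Z_i$. The factor $\pi_1(S_i)$ is generated by boundary loops, as $S_i$ is planar, and these are invisible by step (2).
\item The fundamental group of every new component is invisible, because that component is attached to some $Z_i\times S_i$.
\end{enumerate}

Let $L$ be the kernel of the surjection
$$
\pi_1(P\times S^1)\longrightarrow\pi_1(P)\stackrel{\varrho_*}{\longrightarrow}G\stackrel{\psi}{\longrightarrow}\pi_1(X)*F_0.
$$
By Lemma \ref{reflect}, $L$ is normally generated by the circle factor, the groups of the new components, and the subgroup $\ker\psi$ of $G\subseteq\pi_1(P)$. These are invisible in $\pi_1(M)$ by steps (2) and (4) and Lemma \ref{chamber}(ii). Note also that $L$ contains the fundamental group of every boundary component of $P\times S^1$.

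Let $\phi$ be the quotient map from $\pi_1(M)$ that kills $L$ and all the groups $\pi_1(Z_i\times S_i)$. Its kernel consists of invisible elements. At both ends of each edge, the edge group lies in the subgroup being killed. By van Kampen's theorem, the quotient is therefore
$$
\pi_1(X)*F_0*F_1,
$$
where $F_1$ is the fundamental group of the underlying finite graph. We put $F=F_0*F_1$.

It remains to define $f$. Consider the composite
$$
P\times S^1\longrightarrow P\stackrel{\varrho}{\longrightarrow}Q\stackrel{f_Q}{\longrightarrow}X.
$$
It is null-homotopic on each boundary component. For old components this is Lemma \ref{chamber}(iii). For new components it holds because $\varrho$ takes them to cells. Homotope the composite in a collar so that it takes the whole boundary to a single point of $X$. It then extends to a map $f:M\to X$ that is constant on each $Z_i\times S_i$.

The map $f_*$ kills $\ker\phi$, and by Lemma \ref{chamber}(iii) the induced homomorphism $r$ is the identity on $\pi_1(X)$. Finally, the composite $A\to M\to X$ is homotopic to $\kappa$. This is a homology isomorphism of finite complexes, so it is also an isomorphism on $K$-homology and $K$-theory. Part (i) of Theorem \ref{intro real} follows.
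\end{proof}

\section{Almost flat bundles and $K$-area}\label{bundle sec}

In this section we translate Theorem \ref{man} into a statement about bundles. The next lemma is a form of the well-known correspondence between almost flat bundles and approximate representations \cite{CGM,CD}. We prove it in the version we need.

\begin{lemma}\label{bundle}
Let $g:Y\to Y'$ be a continuous map of finite connected simplicial complexes. Suppose that every asymptotic representation of $\pi_1(Y)$ can be joined, by a pointwise norm continuous path of asymptotic representations, to one of the form $\sigma\circ g_*$ with $\sigma$ an asymptotic representation of $\pi_1(Y')$.

Then for every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-flat bundle over $Y$ is isomorphic to $g^*E'$ for an $\epsilon$-flat bundle $E'$ over $Y'$.
\end{lemma}

\begin{proof}
If not, there are $\epsilon>0$ and $1/k$-flat bundles $E_k$, of ranks $d_k$, none of which has this form. Let $\cQ$ be the corresponding matrix corona. We regard $C(Y,\cQ)$ as a subalgebra of
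$$
\cQ_Y:=\prod_kC(Y,M_{d_k}(\C))\Big/\bigoplus_kC(Y,M_{d_k}(\C)).
$$

Choose functions $\varphi_i\geq0$ supported in the open stars $U_i$, with $\sum\varphi_i^2=1$. If $g^k_{ij}$ are the transition functions of $E_k$, then $E_k$ is the range of the projection $p_k=(\varphi_i\varphi_jg^k_{ij})_{ij}$.

The oscillation of $g^k_{ij}$ tends to zero as $k\to\infty$. So these functions define a constant cocycle with values in $U(\cQ)$, and hence a flat bundle of $\cQ$-modules over $Y$. Let $\pi:\pi_1(Y)\to U(\cQ)$ be its holonomy. The sequence $(p_k)$ represents a projection $p_\pi$ over $C(Y,\cQ)$ that defines this flat bundle.

Let $\sigma$ be given by the hypothesis. Its flat bundle over $Y'$ has a constant cocycle $(h_{ij})$ and a projection $p_\sigma=(\varphi'_i\varphi'_jh_{ij})_{ij}$. Lift $p_\sigma$ to projections $p'_k$ with ranges $E_k'$, and lift the $h_{ij}$ to unitaries $h^k_{ij}$.

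Over the star $U'_j$, the columns $a^k_j=(\varphi'_ih^k_{ij})_i$ satisfy
$$
\|a^k_j(a^k_j)^*-p_k'\|\to0,\qquad\|(a^k_j)^*a^k_l-h^k_{jl}\|\to0,
$$
uniformly on $U_j'$ and on $U_j'\cap U_l'$ respectively. For large $k$, the polar parts of $p'_ka^k_j$ are therefore unitary trivializations of $E'_k$. Their transition functions are uniformly close to the constants $h^k_{jl}$. So $E'_k$ is $\epsilon$-flat for large $k$.

The path from $\pi$ to $\sigma\circ g_*$ gives a homotopy of flat bundles. Hence $p_\pi$ and $p_\sigma\circ g$ are equivalent projections over $C(Y,\cQ)$, and so over $\cQ_Y$. Their lifts $p_k$ and $p'_k\circ g$ are then equivalent for large $k$. Thus $E_k\cong g^*E_k'$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro real}]
Take $M$ and $f$ from Theorem \ref{man}, so that parts (i) and (iii) hold. An asymptotic representation $\pi$ of $\pi_1(M)$ kills $\ker\phi$. So $\pi=\pi'\circ\phi$ for some $\pi':\pi_1(X)*F\to U(\cQ)$. Let $\sigma$ be the restriction of $\pi'$ to $\pi_1(X)$.

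The homomorphisms $\pi'$ and $\sigma\circ r$ agree on $\pi_1(X)$. As $F$ is free and $U(\cQ)$ is path connected, they are joined by a path. Hence $\pi$ is joined to $\sigma\circ f_*$, and Lemma \ref{bundle} gives the first statement in (ii).

If $y\in K^0_{\af}(M)$, then for each $\epsilon>0$ we can now write $y=f^*x_\epsilon$, where $x_\epsilon$ is a difference of $\epsilon$-flat bundles over $X$. As $f^*$ is injective, $x_\epsilon$ does not depend on $\epsilon$, so it is almost flat. This proves the second statement in (ii).

If $X$ is simply connected, then $\sigma$ is trivial. So Lemma \ref{bundle} applies to the map from $M$ to a point, and every sufficiently flat bundle over $M$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro area}]
Take $X$ to be a point. A bundle of sufficiently small curvature is $\delta$-flat for any prescribed $\delta$, so it is trivial by Theorem \ref{intro real}. Its Chern numbers vanish, and so the $K$-area of $M$ is finite when $n$ is even.

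For the last statement, realize $\phi:\pi_1(M)\to F$ by a map from $M$ to a finite graph $\Theta$. The map $M\times N\to\Theta\times N$ is surjective on $\pi_1$, and its kernel on $\pi_1$ consists of invisible elements. By Lemma \ref{bundle}, every sufficiently flat bundle over $M\times N$ is pulled back from $\Theta\times N$. This complex has smaller dimension than $M\times N$, so all Chern numbers of the bundle vanish.
\end{proof}

\section{The primary and secondary pairings}\label{pair sec}

In this section we compare the finite- and infinite-dimensional tests on our manifolds. We use two results from \cite{WilSec}, for separable $C^*$-algebras. The secondary pairing
$$
k^{i+1}(B)\times\tor K_i(B)\to\Q/\Z
$$
is natural for $KK$-morphisms \cite[Proposition 3.2]{WilSec}. If $B$ satisfies the UCT, then every homomorphism $\tor K_i(B)\to\Q/\Z$ is given by pairing with an element of $k^{i+1}(B)$ \cite[Theorem 1.1]{WilSec}.

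\begin{proof}[Proof of Theorem \ref{intro pair}]
In part (i), both bundles are trivial by Theorem \ref{intro real}, so $[V]-[W]=0$. For flat bundles, the relative eta invariant on a torsion class equals the secondary pairing with $[V]-[W]$ \cite[Theorem 4.5]{WilSec}. So it vanishes too.

For part (ii), note that $\Gamma$ is exact, so it embeds coarsely in Hilbert space and has a $\gamma$-element \cite{Tu}. It is also torsion-free, with $M=B\Gamma$. The description of the assembly map by Meyer and Nest \cite{MN} then provides:
\begin{itemize}
\item a separable $C^*$-algebra $B$ satisfying the UCT, with $K_*(B)\cong K_*(M)$;
\item a class $d\in KK(B,C^*\Gamma)$ inducing $\mu$;
\item a class $\eta\in KK(C^*\Gamma,B)$ with $\eta\circ d=1_B$.
\end{itemize}
Here $B$ is the crossed product of the domain of the Dirac morphism, and $d$ and $\eta$ are the descents of the Dirac and dual Dirac morphisms.

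The group $K_i(B)$ is finitely generated. If $x$ has infinite order, the UCT therefore gives $y_0\in K^i(B)$ with $\langle y_0,x\rangle\neq0$. If $x$ is non-zero and torsion, the second result quoted above gives $y_0\in k^{i+1}(B)$ with $\langle y_0,x\rangle_{\mathrm{II}}\neq0$. In either case put $y=y_0\circ\eta$. By naturality, the pairing of $y$ with $\mu(x)=d_*x$ equals the pairing of $y_0$ with $x$.
\end{proof}

\begin{example}
Fix $d\geq2$, and let $X$ be obtained by attaching a four-cell to $S^3$ by a map of degree $d$. Then $K_1(X)=\Z/d$, and Theorem \ref{intro real} applies in every dimension $n\geq16$. The resulting manifold has a class $x\in K_1(M)$ of order $d$.

The class $\mu(x)$ is detected by the secondary pairing on $C^*\Gamma$. On the other hand, $x$ has zero secondary pairing with every sufficiently flat difference bundle, and all its relative eta invariants vanish. This should be compared with torsion in $H_1$, which is always detected by flat line bundles \cite[Example 4.6]{WilSec}.
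\end{example}

\begin{example}
Let $G$ be any finitely presented group, and let $X$ be a finite two-complex with fundamental group $G$. Theorem \ref{man} gives a closed aspherical $16$-manifold whose fundamental group has exactly the same asymptotic representations as $G*F$, for some finitely generated free group $F$. Thus, up to a free factor, the approximate representation theory of every finitely presented group occurs for a closed aspherical manifold of this one dimension.
\end{example}

\end{document}
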